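# Bloch bands at arbitrary contrast: a universal law in the plane and the attainable first bands in space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Bloch bands of $-\rho^{-1}\operatorname{div}A\nabla$ with no restriction on the contrast or the geometry of the periodic coefficients. In the plane, every medium is close to a double-porosity model: all bands, on the whole Brillouin zone, obey Zhikov's dispersion law, with an explicit error that depends only on the homogenized matrix. If $A\ge I$ and $\rho=1$, classical homogenization holds in the plane with absolute constants. In dimension $d\ge3$, the long-wave limits of the first band of such media are exactly the Lévy–Khintchine symbols that dominate $|\eta|^2$. Without the lower bound, a continuous function $f$ is a uniform limit of first bands in dimension $d\ge 3$ if and only if $f(n\theta)\le n^2f(\theta)$ for all integers $n$.

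## 1. Introduction

### 1.1 Setting

Let $Y=[0,1)^d$ and $\mathcal B=[-\pi,\pi]^d$. A *medium* is a measurable $\mathbb Z^d$-periodic pair $(A,\rho)$, where $A$ is real symmetric positive definite, $\rho>0$, and $\int_Y\rho=1$. We assume that $A^{\pm1}$ and $\rho^{\pm1}$ are bounded, but no constant in our theorems depends on these bounds. Put
$$L=-\rho^{-1}\operatorname{div}A\nabla,\qquad E(u)=\int_YA\nabla u\cdot\nabla\bar u,$$
$$H_\theta=\{u\in H^1_{\rm loc}(\mathbb R^d):u(x+k)=e^{ik\cdot\theta}u(x)\text{ for }k\in\mathbb Z^d\}.$$
The dot product is bilinear. The form $E$ on $H_\theta$ defines an operator $L(\theta)$ in $L^2(Y,\rho)$. Its eigenvalues $\lambda_1(\theta)\le\lambda_2(\theta)\le\cdots$ are the Bloch bands. The operator $L_\varepsilon$ with coefficients $A(x/\varepsilon),\rho(x/\varepsilon)$ has bands $\varepsilon^{-2}\lambda_n(\varepsilon\eta)$.

Let $w$ be the harmonic coordinates: $\operatorname{div}A\nabla w_j=0$, and $w(x)-x$ is periodic. The homogenized matrix $q$ satisfies
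$$q\xi=\int_YA\nabla(\xi\cdot w),\qquad |\xi|_q^2:=q\xi\cdot\bar\xi=E(\xi\cdot w)\qquad(\xi\in\mathbb C^d).$$
The test function $e^{i\theta\cdot w}$ gives $\lambda_1(\theta)\le|\theta|_q^2$.

A medium is *coercive* if $\rho=1$ and $A\ge I$. In that case $q\ge I$, and on $\mathcal B$ we have $\lambda_1(\theta)\ge|\theta|^2$ and $\lambda_2(\theta)\ge\pi^2$. A medium is *two-phase* if $\rho=1$ and $A=aI$, where the scalar function $a$ takes two values.

### 1.2 Previous results

For a fixed medium, $\lambda_1$ is analytic near $0$ [CV], and its quartic Taylor term, the Burnett tensor, is nonpositive [COV]. Birman and Suslina [BS] proved an $O(\varepsilon)$ norm-resolvent estimate, with a constant depending on the contrast.

Briane and Vanninathan [BV] asked what survives for uniformly coercive media when the contrast diverges as $\varepsilon\to0$. For $d=2$, building on Briane and Casado-Díaz [BC], they proved convergence of the first eigenvalue whenever the homogenized matrices converge, without a rate. They also showed that the rescaled Burnett tensor tends to zero under an $L^1$ bound and a weighted Poincaré hypothesis. For $d=3$ they found a fibre structure whose limit, $\gamma+|\eta|^2$ for small $\eta$ with $\eta_3\ne0$, is discontinuous at the origin.

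For soft inclusions at critical contrast, the limit spectrum was found by Hempel and Lienau [HL] and Zhikov [Z]. Quantitative resolvent and spectral estimates for this and other degenerating models are proved in [CC, CKS, CK]. These results concern specified families of microstructures, and their constants depend on the geometry.

On bounded domains, limits of conduction energies are Dirichlet forms [Mo]. Camar-Eddine and Seppecher [CS] determined which forms occur in dimension three, without a constraint of vanishing period. Prescribed dispersion curves have been designed for discrete chains by matching Fourier coefficients [K]; for a general target this requires springs of both signs.

### 1.3 New results in the plane

Let $d=2$. A *tile* is a Jordan domain $D$ with null boundary whose integer translates are disjoint and cover the plane up to a null set. We identify quasi-periodic functions with their restrictions to $D$.

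In $L^2(D,\rho)$, let $G$ be the inverse of $L$ with Dirichlet conditions, and let $\Pi$ be the orthogonal projection onto the constants. For $Q>0$ define
$$Z_Q=(G+Q^{-1}\Pi)^{-1},$$
with eigenvalues $\zeta_1(Q)\le\zeta_2(Q)\le\cdots$. This is the operator of the form $c+v\mapsto Q|c|^2+E(v)$ on $\mathbb C\oplus H_0^1(D)$, that is, the Fourier symbol of Zhikov's two-scale operator. If $(\mu_j,\varphi_j)$ are the normalized Dirichlet eigenpairs, the eigenvalues of $Z_Q$ other than the $\mu_j$ are the solutions of
$$\zeta+\zeta^2\sum_j\frac{|\int_D\varphi_j\rho|^2}{\mu_j-\zeta}=Q .$$

**Theorem 1 (universal planar law).** *For any planar medium, put $\tau=\|q^{-1}\|^{1/2}$. There is a tile such that, for all $\theta\in\mathcal B\setminus\{0\}$, $n\ge1$ and $\varepsilon>0$,*
$$\left|\lambda_n(\theta)^{-1/2}-\zeta_n(q\theta\cdot\theta)^{-1/2}\right|\le24\,\tau,$$
$$\left\|(1+\varepsilon^{-2}L(\theta))^{-1}-(1+\varepsilon^{-2}Z_{q\theta\cdot\theta})^{-1}\right\|\le24\,\tau\varepsilon .$$

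The number $\tau$ is the time that the slowest homogenized plane wave needs to travel one cell length. So the model predicts the period of every Bloch wave to within a fixed multiple of that time. The tile depends on the medium, but not on $n$, $\theta$ or $\varepsilon$.

**Corollary.** *Let $\varepsilon_j\to0$, and consider planar media with $q_j\to q>0$. Along a subsequence,*
$$\varepsilon_j^{-2}\lambda_n^{(j)}(\varepsilon_j\eta)\to F_n(q\eta\cdot\eta)\qquad(n\ge1,\ \eta\ne0),$$
*where the functions $F_n:(0,\infty)\to[0,\infty]$ are nondecreasing and $\sup F_n\le\inf F_{n+1}$.*

Thus no such planar limit has a decreasing band, overlapping bands, or any anisotropy other than that of $q$.

**Theorem 2 (contrast-free homogenization).** *There are absolute constants $c,C>0$ such that every coercive planar medium has the following properties.*

1. *The band $\lambda_1$ extends holomorphically to $\{\theta\in\mathbb C^2:|\theta|_q<c\}$, where $|\lambda_1(\theta)-q\theta\cdot\theta|\le C|\theta|_q^4$. Its Taylor term of degree $m$ is bounded by $C^m|\theta|_q^m$.*
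2. *On $\mathcal B\setminus\{0\}$,*
$$0\le\frac1{\lambda_1(\theta)}-\frac1{q\theta\cdot\theta}\le C .$$
3. *In the operator norm of $L^2(\mathbb R^2)$,*
$$\|(1+L_\varepsilon)^{-1}-(1-\operatorname{div}q\nabla)^{-1}\|\le\frac{\varepsilon}{2\pi}+C\varepsilon^2 .$$

This gives the planar conclusions of [BV] with rate $\varepsilon^2$ whenever the homogenized matrices stay bounded, the error being measured against $q^\varepsilon$. Neither the $L^1$ bound nor the Poincaré hypothesis is needed.

### 1.4 New results in higher dimensions

The heat kernel of $L(0)$ with respect to $\rho\,dx$ tends uniformly to $1$. Call $t$ a *mixing time* if this kernel is at least $3/4$ at time $t$.

**Theorem 3 (spring representation).** *For any medium in any dimension, and any mixing time $t$, there are summable $c_k\ge0$ such that*
$$\Psi(\theta)=\sum_{k\in\mathbb Z^d}c_k(1-\cos k\cdot\theta)\quad\text{satisfies}\quad 0\le\frac1\Psi-\frac1{\lambda_1}\le14\,t\quad\text{on }\mathcal B\setminus\{0\}.$$
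*For coercive media, $t$ can be chosen to depend only on $d$. Then $(1+L_\varepsilon)^{-1}$ is within $\varepsilon/(2\pi)+C_d\varepsilon^2$, in operator norm, of the Fourier multiplier $\mathbf 1_{\mathcal B}(\varepsilon\eta)(1+\varepsilon^{-2}\Psi(\varepsilon\eta))^{-1}$.*

**Theorem 4 (all finite coercive limits).** *Let $d\ge3$ and $\varepsilon_j\to0$. A function $\Lambda:\mathbb R^d\to[0,\infty)$ is the a.e. limit of $\varepsilon_j^{-2}\lambda_1^{(j)}(\varepsilon_j\,\cdot)$ for some coercive media if and only if, almost everywhere,*
$$\Lambda(\eta)=\gamma+\Sigma\eta\cdot\eta+\int_{\mathbb R^d\setminus\{0\}}(1-\cos y\cdot\eta)\,\nu(dy),\tag{1}$$
*where $\gamma\ge0$, $\Sigma\ge I$, $\nu\ge0$ and $\int\min(1,|y|^2)\,d\nu<\infty$. Every function (1) is obtained with two-phase coercive media, locally uniformly on $\mathbb R^d\setminus\{0\}$.*

The anomalous limit of [BV] corresponds to $\Sigma=I$ and $\nu=0$.

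**Theorem 5 (the inverse problem for the first band).** *Let $d\ge3$, and let $f:\mathbb R^d/2\pi\mathbb Z^d\to[0,\infty)$ be continuous. The following are equivalent:*

1. *$f$ is a uniform limit of first bands of media;*
2. *$f$ is a uniform limit of first bands of two-phase media;*
3. *$f(n\theta)\le n^2f(\theta)$ for all $\theta$ and all $n\in\mathbb Z$.*

**Example.** Let $g$ be any even continuous periodic function with values in $[1,4]$. Then $f=\min(M|\theta|^2,g)$ on $\mathcal B$ satisfies condition 3. So for $d\ge3$, away from the origin, the first band can approximate any even shape whose values lie within a factor of four.

This example also shows that the dimension restrictions are necessary. If $\|\lambda_1-f\|_\infty\le1/2$, then $q\ge MI/2$, as one sees by testing at $|\theta|=M^{-1/2}$. The conclusion of Theorem 1 would then bound the oscillation of $\lambda_1^{-1/2}$ on $\mathcal B\cap\{|\theta|\ge1\}$ by $49\sqrt{2/M}$. Take $g$ nonconstant on that set and $M$ large. It follows that Theorem 1 has no analogue for $d\ge3$, and that Theorem 5 fails for $d=2$.

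## 2. Proof of Theorem 1

We use the streamlines of two cell currents as coordinates. The length–area method of Grötzsch and Ahlfors–Beurling controls oscillations along them. We then cut the torus along two streamlines near which there is little mass, and apply the maximum principle. A qualitative form of the interplay between curves and the maximum principle appears in [BC].

### 2.1 Stream coordinates

Choose a positively oriented Lagrange–Gauss reduced basis $k_1,k_2$ of $\mathbb Z^2$ for the form $q^{-1}$. Put $\xi_j=q^{-1}k_j$ and $R_j=\xi_j\cdot k_j$. The $R_j$ are the successive minima of the form, so $R_j\le\tau^2$. Reducedness gives $|\xi_1\cdot k_2|\le\frac12\sqrt{R_1R_2}$.

The Gram matrix $(\xi_i\cdot k_j)$ therefore lies between $\frac12$ and $\frac32$ times its diagonal. For complex vectors and scalars this implies
$$|\xi\cdot k_j|\le a|\xi'\cdot k_j|\ \ (j=1,2)\quad\Longrightarrow\quad|\xi|_q\le\sqrt3\,a|\xi'|_q,\tag{2}$$
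$$|t_1|\sqrt{R_1}+|t_2|\sqrt{R_2}\le2|t_1\xi_1+t_2\xi_2|_q.\tag{3}$$

Let $h_j=\xi_j\cdot w$ and $J_j=A\nabla h_j$. The field $J_j$ is periodic and divergence free, with mean $k_j$. Define $T=(T_1,T_2)$, up to an additive constant, by
$$dT_1=\det(\,\cdot\,,J_2),\qquad dT_2=\det(J_1,\,\cdot\,).$$
Then $T(x+k_j)=T(x)+e_j$ and $\operatorname{div}\big((A/\det A)\nabla T_j\big)=0$.

We use the following theorem of Alessandrini and Nesi [AN]. Suppose that the components of a planar map solve a divergence-form equation with symmetric, periodic, measurable, uniformly elliptic coefficients, and that the map is the sum of an invertible linear map and a periodic map. Then it is a homeomorphism of $\mathbb R^2$. In particular, $T$ is a homeomorphism.

For continuous $u\in H_\theta$, write $U(s,t)=u(T^{-1}(s,t))$ and set
$$o_1(t)=\operatorname{diam}U([0,1]\times\{t\}),\qquad o_2(s)=\operatorname{diam}U(\{s\}\times[0,1]),$$
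$$\ell_1(u)=\int_0^1U(0,t)\,dt,\qquad \ell_2(u)=\int_0^1U(s,0)\,ds.$$
Norms of functions of one variable are taken on $(0,1)$.

**Lemma 6.** *For any choice of the additive constant, any $\theta$, and any continuous $u\in H_\theta$:*

*(i) $\|o_j\|_2^2\le R_jE(u)$.*

*(ii) The vector $p\in\mathbb C^2$ defined by $p\cdot k_j=(e^{i\theta\cdot k_j}-1)\ell_j(u)$ satisfies $|p|_q^2\le E(u)$.*

*(iii) $\int_Y|u|^2A\nabla h_1\cdot\nabla h_1\le R_1\int_0^1\max_s|U(s,t)|^2dt$, and symmetrically for $h_2$.*

*Proof.* First let $A$ and $u$ be smooth. A nonzero real linear combination of $h_1,h_2$ has a periodic gradient whose zeros are isolated and of negative index, by the Hartman–Wintner theorem. By the Poincaré–Hopf theorem on the torus, there are no zeros. Hence $\Delta=\det(J_1,J_2)=\det\nabla T$ never vanishes. Its mean is $1$, so it is positive.

In the new coordinates, $ds\,dt=\Delta\,dx$ and $\partial_s=\Delta^{-1}J_1\cdot\nabla$. Thus
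$$\partial_sh_1=\Delta^{-1}A\nabla h_1\cdot\nabla h_1,\qquad\int_0^1\partial_sh_1\,ds=\xi_1\cdot k_1=R_1.$$
This gives (iii). By Cauchy–Schwarz, $|\partial_sU|^2\le(\partial_sh_1)\,\Delta^{-1}A\nabla u\cdot\nabla\bar u$. Therefore
$$o_1(t)^2\le\Big(\int_0^1|\partial_sU|\,ds\Big)^2\le R_1\int_0^1\Delta^{-1}A\nabla u\cdot\nabla\bar u\,ds.$$
Integration in $t$ gives (i). The case $j=2$ is symmetric.

On $D=T^{-1}((0,1)^2)$ we have $\int_DJ_1\cdot\nabla u=\iint\partial_sU=p\cdot k_1$, and likewise for $J_2$. By linearity,
$$\int_DA\nabla u\cdot\nabla(\xi\cdot w)=p\cdot q\xi\qquad(\xi\in\mathbb C^2).$$
Taking $\xi=\bar p$ and applying Cauchy–Schwarz gives (ii).

For measurable $A$, mollify $A$ and keep $k_1,k_2$ fixed; the argument above did not use reducedness. The homogenized matrices converge, and the fields $\nabla h_j$ and $J_j$ converge in $L^2(Y)$. The maps $T$, with their value at $0$ fixed, converge uniformly by the De Giorgi–Nash estimate. Their inverses also converge uniformly, because the limiting inverse is uniformly continuous. So (i)–(iii) pass to the limit for smooth $u$. Finally, mollify $u$. ∎

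Write $\ell=\ell_1$, and put
$$M_1(t)=\max_{0\le s\le1}|U(s,t)-\ell(u)|,\qquad M_2(s)=\max_{0\le t\le1}|U(s,t)-\ell(u)|.$$
Every horizontal segment of the square meets every vertical one, so $|U(s,t)-U(s',t')|\le o_1(t)+o_2(s')$. Averaging gives
$$|\ell_1-\ell_2|\le\|o_1\|_1+\|o_2\|_1,\qquad M_2\le o_2+\|o_1\|_1,\qquad M_1\le o_1+\|o_2\|_1+|\ell_1-\ell_2|.$$
By Lemma 6(i),
$$|\ell_1-\ell_2|\le2\tau\sqrt{E(u)},\qquad\|M_2\|_2\le2\tau\sqrt{E(u)},\qquad\|M_1\|_2\le4\tau\sqrt{E(u)}.\tag{4}$$

### 2.2 Choice of the tile

Push the probability measure $\rho\,dx$ on the torus forward by $T_j \bmod 1$. By the weak $(1,1)$ maximal inequality, some point of $\mathbb R/\mathbb Z$ has the property that, for every $r>0$, the interval of radius $r$ about it has mass at most $8r$. Indeed, the points where this fails have Lebesgue measure at most $3/4$. Choose the additive constants so that this point is $0$ for both $j$.

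Set $D=T^{-1}((0,1)^2)$ and $\delta(x)=\operatorname{dist}(T(x),\partial[0,1]^2)$. Then $\partial D$ is null, $D$ is a tile, and
$$\int_{\{x\in D:\,\delta(x)\le r\}}\rho\,dx\le16r.\tag{5}$$

Regard $H_0^1(D)$ as a subspace of $H_\theta$ by quasi-periodic extension. For $u\in H_\theta$, let $Pu\in H^1_0(D)$ be the function for which $u-Pu$ is $A$-harmonic in $D$. Then $E(u)=E(Pu)+E(u-Pu)$.

**Lemma 7.** *For every $\theta$, the functional $\ell$ extends continuously to $H_\theta$ and vanishes on $H^1_0(D)$. Moreover,*
$$\|u-Pu-\ell(u)\|_{L^2(D,\rho)}\le18\,\tau\sqrt{E(u)}.\tag{6}$$

*Proof.* Let $u\in H_\theta$ be continuous, and put $v=u-Pu$. Every boundary point of a Jordan domain is regular for the Laplacian, hence also for $\operatorname{div}A\nabla$ [LSW]. So $v$ is continuous and equals $u$ on $\partial D$. In particular $\ell(v)=\ell(u)$.

For $0\le r\le1/2$, define the nonincreasing function
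$$\phi(r)=\max_{[r,1-r]^2}|v\circ T^{-1}-\ell(v)|^2.$$
By the maximum principle, the maximum is attained on the boundary of this square. With $M_1,M_2$ formed from $v$, we get
$$\phi(r)\le M_1(r)^2+M_1(1-r)^2+M_2(r)^2+M_2(1-r)^2.$$
The layer-cake formula, (5) and (4) now give
$$\int_D|v-\ell(v)|^2\rho\le\int_D\phi(\delta(x))\rho\,dx\le16\int_0^{1/2}\phi(r)\,dr\le320\,\tau^2E(v).$$
This proves (6) for continuous $u$. It also shows that $\ell$ is bounded in the $H^1$ norm, so the remaining assertions follow by density. ∎

### 2.3 The norm of $\ell$

For $\theta\in\mathcal B\setminus\{0\}$, give $H_\theta$ the Hilbert norm $\sqrt E$.

**Lemma 8.** *In this norm, $\big|\,\|\ell\|-|\theta|_q^{-1}\big|\le6\tau$.*

*Proof.* For $u=e^{i\theta\cdot w}$ we have $|u|=1$ and $E(u)=|\theta|_q^2$. By (4), $|\ell(u)|\ge1-2\tau|\theta|_q$. Hence $\|\ell\|\ge|\theta|_q^{-1}-2\tau$.

For the upper bound, define $z\ne0$ by $z\cdot k_j=e^{i\theta\cdot k_j}-1$. For any continuous $u\in H_\theta$, (2) and (4) give
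$$|p-\ell(u)z|_q\le2\sqrt3\,\tau\sqrt{E(u)}\,|z|_q.$$
By Lemma 6(ii), $\|\ell\|\le|z|_q^{-1}+2\sqrt3\,\tau$.

Choose $\theta'\in\theta+2\pi\mathbb Z^2$ with $|\theta'\cdot k_j|\le\pi$ for both $j$. For $|x|\le\pi$ we have $|e^{ix}-1-ix|\le\frac\pi4|x|\,|e^{ix}-1|$. Also $|\theta'\cdot k_j|\le\tau|\theta'|_q$. So (2) yields
$$|z-i\theta'|_q\le\tfrac{\sqrt3\pi}4\tau|\theta'|_q|z|_q,\qquad\text{whence}\qquad|z|_q^{-1}\le|\theta'|_q^{-1}+\tfrac{\sqrt3\pi}4\tau.$$
If $\theta'\ne\theta$, then $|\theta'|\ge\pi$ and $|\theta'|_q^{-1}\le\tau/\pi$. Since $2\sqrt3+\sqrt3\pi/4+1/\pi<6$, the lemma follows in both cases. ∎

### 2.4 Conclusion

Let $X:H_\theta\to L^2(D,\rho)$ be the compact restriction map, so that $XX^*=L(\theta)^{-1}$. The functional $\ell$ is nonzero, as a quasi-periodic bump on one side of the tile shows. Define
$$\widetilde Xu=Pu+\frac{\ell(u)}{|\theta|_q\,\|\ell\|}\,\mathbf 1 .$$
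The operator $P$ is an orthogonal projection, and $\ell$ vanishes on its range. Therefore
$$\widetilde X\widetilde X^*=G+|\theta|_q^{-2}\Pi.$$
Lemmas 7 and 8 give $\|X-\widetilde X\|\le24\tau$. Singular values are $1$-Lipschitz in operator norm, which proves the first estimate.

For the second, set $\mathcal R=(1+\varepsilon^2XX^*)^{-1}$ and define $\widetilde{\mathcal R}$ similarly. The two resolvents in the theorem are $1-\mathcal R$ and $1-\widetilde{\mathcal R}$. Their difference is
$$\varepsilon^2\mathcal R\big[X(X-\widetilde X)^*+(X-\widetilde X)\widetilde X^*\big]\widetilde{\mathcal R}.$$
Both $\varepsilon\mathcal RX$ and $\varepsilon\widetilde X^*\widetilde{\mathcal R}$ have norm at most $1/2$. So the difference has norm at most $24\tau\varepsilon$. ∎

*Proof of the Corollary.* For $r\ge0$, let $s_{n,j}(r)$ be the square root of the $n$th largest eigenvalue of $\varepsilon_j^2G_j+r^2\Pi_j$. It is a singular value of the row operator $(\varepsilon_jG_j^{1/2},\,r\Pi_j)$, so it is nondecreasing and $1$-Lipschitz in $r$. Rank-one interlacing gives $s_{n+1,j}(r)\le s_{n,j}(0)$.

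Along a diagonal subsequence, each $s_{n,j}$ converges locally uniformly or tends to $+\infty$ everywhere. By Theorem 1,
$$\big|\varepsilon_j\lambda_n^{(j)}(\varepsilon_j\eta)^{-1/2}-s_{n,j}(1/|\eta|_{q_j})\big|\le24\tau_j\varepsilon_j\to0.$$
The assertions follow. ∎

## 3. Proof of Theorem 2

Here $\tau\le1$. Let $\mathcal V$ be the space of periodic $H^1$ functions of mean zero, with norm $\sqrt E$.

Let $v\in\mathcal V$. Since $H^1_0(D)\subset H_{(\pi,\pi)}$, we have $\|Pv\|_{L^2}\le\sqrt{E(v)}$. Hence (6) gives
$$|\ell(v)|\le\|v-\ell(v)\|_{L^2}\le19\sqrt{E(v)}.$$
Apply Lemma 6(iii) and (4) to $v-\ell(v)$, and use density. We obtain $\int_Y|v|^2A\nabla h_j\cdot\nabla h_j\le23^2R_jE(v)$. By (3), for $\theta\in\mathbb C^2$ and $h=\theta\cdot w$,
$$\int_Y|v|^2A\nabla h\cdot\nabla\bar h\le46^2\,|\theta|_q^2E(v)\qquad(v\in\mathcal V).\tag{7}$$
This inequality takes the place of the weighted Poincaré hypothesis of [BV].

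**Part 1.** On periodic functions consider the bilinear form, holomorphic in $\theta$,
$$b_\theta(v,\varphi)=\int_YA(\nabla v+iv\nabla h)\cdot(\nabla\varphi-i\varphi\nabla h).$$
We have $b_\theta(1,1)=q\theta\cdot\theta$. Because $A\nabla h$ is divergence free,
$$b_\theta(1,\varphi)=b_\theta(\varphi,1)=f_\theta(\varphi):=\int_Y\varphi\,A\nabla h\cdot\nabla h.$$
By (7), $\|f_\theta\|_{\mathcal V'}\le46|\theta|_q^2$. Also by (7), $b_\theta-b_0$ has norm at most $C|\theta|_q$ on $\mathcal V$ when $|\theta|_q\le1$. Finally, $\|v\|_{L^2}^2\le E(v)/(4\pi^2)$ on $\mathcal V$.

Consequently, for $|\theta|_q<c$ and $|\lambda|<2$, the equation
$$b_\theta(v,\varphi)-\lambda\int_Yv\varphi=-f_\theta(\varphi)\qquad(\varphi\in\mathcal V)$$
has a unique solution $v_{\theta,\lambda}\in\mathcal V$. It is holomorphic in $(\theta,\lambda)$ and has norm at most $C|\theta|_q^2$. The function $1+v_{\theta,\lambda}$ is an eigenfunction of $b_\theta$ with eigenvalue $\lambda$ exactly when
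$$\lambda=q\theta\cdot\theta+f_\theta(v_{\theta,\lambda}).$$
The last term is bounded by $C|\theta|_q^4$. For a small absolute $c$, Rouché's theorem gives a unique root in $|\lambda|<1$. It is simple, and so depends holomorphically on $\theta$.

For real $\theta$, multiplication by $e^{ih}$ maps the periodic $H^1$ functions onto $H_\theta$, by (7), and carries $b_\theta$ to the energy form. The root is thus a Bloch eigenvalue. Since $\lambda_2\ge\pi^2$, it is $\lambda_1(\theta)$. Cauchy's estimates on complex lines bound the Taylor terms.

**Part 2.** The lower bound was noted in §1.1. For $|\theta|_q<c$, the upper bound follows from Part 1, after decreasing $c$ if necessary. For $|\theta|_q\ge c$, Theorem 1 and $\|G\|\le1$ give $\lambda_1^{-1/2}\le(1+c^{-2})^{1/2}+24$.

**Part 3.** Apply the next lemma with $m(\theta)=q\theta\cdot\theta$. Removing the cutoff costs at most $\varepsilon^2/\pi^2$, since $q\ge I$. ∎

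**Lemma 9.** *Consider a coercive medium in any dimension. Suppose $m>0$ and $|1/m-1/\lambda_1|\le C_0$ on $\mathcal B\setminus\{0\}$. Then $(1+L_\varepsilon)^{-1}$ differs in norm from the multiplier $\mathbf 1_{\mathcal B}(\varepsilon\eta)(1+\varepsilon^{-2}m(\varepsilon\eta))^{-1}$ by at most $\varepsilon/(2\pi)+(C_0+\pi^{-2})\varepsilon^2$.*

*Proof.* After rescaling and the Floquet transform, the multiplier has fibres $(1+\varepsilon^{-2}m(\theta))^{-1}P_\theta$, where $P_\theta$ projects onto $e^{i\theta\cdot x}$.

Let $u$ be a normalized first eigenfunction of $L(\theta)$. Fourier series give $\pi^2\|(1-P_\theta)u\|^2\le\|\nabla u\|^2\le\lambda_1$. So the projection onto $u$ differs from $P_\theta$ by at most $\sqrt{\lambda_1}/\pi$.

In $(1+\varepsilon^{-2}L(\theta))^{-1}$, discarding the higher eigenvalues costs at most $\varepsilon^2/\pi^2$. Replacing the projection costs at most
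$$\frac{\varepsilon^2}{\varepsilon^2+\lambda_1}\,\frac{\sqrt{\lambda_1}}\pi\le\frac\varepsilon{2\pi}.$$
Replacing $\lambda_1$ by $m$ costs at most $C_0\varepsilon^2$. ∎

## 4. Proof of Theorem 3

The proof combines Nummelin's splitting of a Markov kernel [N] with the interpretation of traces as sums over loops.

Let $p_t\ge0$ be the heat kernel of $L$ on $\mathbb R^d$ with respect to $\rho\,dx$. The operator $K_\theta=e^{-tL(\theta)}$ has kernel
$$K_\theta(x,y)=\sum_kp_t(x,y+k)e^{ik\cdot\theta},$$
and $K_0(x,y)\ge3/4$. Define Hermitian kernels
$$W_\theta(x,y)=\frac34\,\frac{K_\theta(x,y)}{K_0(x,y)},\qquad V_\theta=K_\theta-W_\theta.$$
Both have nonnegative Fourier coefficients in $\theta$. We have $|W_\theta|\le3/4$ and $|V_\theta|\le V_0$ pointwise, and $V_0$ has row integrals $1/4$. Hence $\|W_\theta\|\le3/4$ and $\|V_\theta\|\le1/4$.

Consider the self-adjoint Hilbert–Schmidt operator
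$$S_\theta=(1-V_\theta)^{-1/2}W_\theta(1-V_\theta)^{-1/2}.$$
At $\theta=0$ it is the projection onto the constants. For $m=2,4$,
$$\operatorname{tr}S_\theta^m=\sum_{j_1,\dots,j_m\ge0}\operatorname{tr}\big(W_\theta V_\theta^{j_1}\cdots W_\theta V_\theta^{j_m}\big).$$
Each term is the integral of a product of kernels. So $\operatorname{tr}S_\theta^m$ is real and has nonnegative Fourier coefficients with sum $1$. In particular $\operatorname{tr}S_\theta^2\le1$, and
$$\Psi(\theta)=\frac3{16t}\big(1-\operatorname{tr}S_\theta^4\big)$$
has the required form.

Fix $\theta\in\mathcal B\setminus\{0\}$ and drop the subscript. Put $\kappa=1-e^{-t\lambda_1}$, so that
$$0\le\frac1\kappa-\frac1{t\lambda_1}\le1.\tag{8}$$
Let
$$\sigma=1-\sup\operatorname{spec}S=\inf_{\|f\|=1}\frac{\langle(1-K)f,f\rangle}{\langle(1-V)f,f\rangle}.$$
The numerator $x$ has minimum $\kappa$. The denominator equals $x+\langle Wf,f\rangle$ and lies between $3/4$ and $x+3/4$. Thus $\kappa/(\kappa+3/4)\le\sigma\le4\kappa/3$, that is,
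$$0\le\frac1\sigma-\frac3{4\kappa}\le1.\tag{9}$$
The same quotient is always at most $4/3$, so $S\ge-1/3$.

We claim that
$$0\le\frac1{1-\operatorname{tr}S^4}-\frac1{4\sigma}\le\frac{13}6.\tag{10}$$
If $\sigma>1/2$, then $\|S\|\le1/2$ and $\operatorname{tr}S^4\le1/4$, which gives (10).

If $\sigma\le1/2$, then $1-\sigma$ is an eigenvalue of $S$. Put $y=(1-\sigma)^2\ge1/4$. The squares of the other eigenvalues sum to at most $1-y$. Hence $y^2\le\operatorname{tr}S^4\le y^2+(1-y)^2$, and
$$\frac1{2(1-y)}\le\frac1{1-\operatorname{tr}S^4}\le\frac1{2(1-y)}+\frac1{2y}.$$
Since $\frac1{2(1-y)}=\frac1{4\sigma}+\frac1{4(2-\sigma)}$, we again obtain (10).

Combining (8)–(10),
$$0\le\frac1\Psi-\frac1{\lambda_1}\le\frac{16t}3\Big(\frac{13}6+\frac14+\frac3{16}\Big)<14t.$$

For a coercive medium, Nash's inequality on the torus gives $\|e^{-L(0)}\|_{L^1\to L^2}\le C_d$, using only $A\ge I$ (see [D, §2.4]). The spectral gap is at least $4\pi^2$. So for $t\ge2$ we have $|K_0(x,y)-1|\le C_d^2e^{-4\pi^2(t-2)}$, and there is a mixing time depending only on $d$. Lemma 9 gives the resolvent estimate. ∎

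## 5. Building media from networks

In this section $d\ge3$. Realizing interactions by thin conducting fibres is a classical idea, due to Fenchenko and Khruslov and developed in [CS]. We need a version that is uniform in $\theta$.

**Lemma 10.** *The first band of a medium with smooth $\rho$ is a uniform limit of first bands of two-phase media. If $\rho=1$ and $A=aI\ge I$, the approximating media can be chosen coercive.*

*Proof.* By Moser's theorem [Ms], there is a diffeomorphism of the torus, isotopic to the identity, with Jacobian $\rho$. Its lift commutes with integer translations. This change of variables preserves all bands and reduces us to $\rho=1$.

We now use two classical density results. Every symmetric uniformly elliptic matrix field is an H-limit of scalar fields with common ellipticity bounds [MS]. Every scalar field with values in $[\alpha,\beta]\subset(0,\infty)$ is an H-limit of fields with values in $\{\alpha,\beta\}$ [A, Chapter 2].

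Under common ellipticity bounds, H-convergence implies Γ-convergence of the energies on each $H_\theta$. By Rellich's theorem, $\lambda_1(\theta)$ converges. The convergence is uniform because $\sqrt{\lambda_1}$ is Lipschitz in $\theta$ with constant $\|A\|_\infty^{1/2}$. ∎

A *network* $\Gamma$ has finitely many vertices $i$, with masses $m_i>0$, and finitely many edges $e$. Each edge has endpoints $e_-,e_+$, a conductance $c_e>0$ and a shift $k_e\in\mathbb Z^d$. Loops and disconnected networks are allowed. Put
$$\mathcal E_\theta(z)=\sum_ec_e|e^{ik_e\cdot\theta}z_{e_+}-z_{e_-}|^2,\qquad\lambda_\Gamma(\theta)=\min_{z\ne0}\frac{\mathcal E_\theta(z)}{\sum_im_i|z_i|^2}.$$
Fix closed balls $B_i$ all of whose integer translates are pairwise disjoint. Let $H_\theta^\circ$ consist of the $u\in H_\theta$ that equal a constant $z_i$ on each $B_i$.

**Lemma 11.** *For each $\delta>0$ there is a bounded periodic function $b\ge0$ such that, for all $\theta$ and all $u\in H^\circ_\theta$:*

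*(i) $\int_Yb|\nabla u|^2\ge(1-\delta)\mathcal E_\theta(z)$.*

*(ii) If $u$ is Lipschitz, there is $\tilde u\in H_\theta^\circ$ with the same values $z_i$ such that*
$$\|\tilde u-u\|_{H^1(Y)}\le\delta\|u\|_{W^{1,\infty}},\qquad\int_Yb|\nabla\tilde u|^2\le(1+\delta)\mathcal E_\theta(z).$$

*Proof.* Join $\partial B_{e_-}$ to $\partial B_{e_+}+k_e$ by a smooth arc of length $l_e$ that is radial near its ends and otherwise avoids all translated balls. Since $d\ge3$, general position makes the projections of these arcs to the torus embedded and disjoint.

Prolong each arc slightly into its end balls, and use tubular coordinates $(s,y)$, with $s$ the arclength and $y\in\mathbb R^{d-1}$. Let
$$N_e(r)=\{-r<s<l_e+r,\ |y|<r\}.$$
Fix $r_0$ so small that the tubes $N_e(r_0)$ are embedded and disjoint in the torus, and meet the balls only at their own ends, where $s\le0$ or $s\ge l_e$. For $r<r_0$, set $b=c_el_e/|\{|y|<r\}|$ on $N_e(r)$ and its translates, and $b=0$ elsewhere.

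On $N_e(r)$ the metric is Euclidean in $(s,y)$ up to a factor $1+O(r)$, and the two end discs lie in the balls. Cauchy–Schwarz along the lines $y=\text{const}$ gives (i) for small $r$.

For (ii), define $g$ on $N_e(r_0)$ to equal $z_{e_-}$ for $s\le0$, to equal $e^{ik_e\cdot\theta}z_{e_+}$ for $s\ge l_e$, and to be affine in $s$ in between. An arc has zero capacity when $d\ge3$. So there are cutoffs $\chi_r$, compactly supported in $N_e(r_0)$ and equal to $1$ on $N_e(r)$, with $\|\chi_r\|_{H^1}\to0$ as $r\to0$.

Put $\tilde u=u+\chi_r(g-u)$ on each tube, extend this modification quasi-periodically, and leave $u$ unchanged elsewhere. The values on the balls are preserved. We have $\|\tilde u-u\|_{H^1}=o(1)\|u\|_{W^{1,\infty}}$ and $\int_Yb|\nabla\tilde u|^2=(1+O(r))\mathcal E_\theta(z)$, uniformly in $\theta$. ∎

For a constant $\alpha>0$ and a density $\rho$, define
$$\lambda^\circ(\theta)=\min_{u\in H_\theta^\circ\setminus\{0\}}\frac{\int_Y(\alpha+b)|\nabla u|^2}{\int_Y\rho|u|^2}.\tag{11}$$
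Add a constant $M$ to the conductivity $\alpha+b$ on the balls. By weak compactness, the resulting first bands increase pointwise to $\lambda^\circ$ as $M\to\infty$. They are continuous, so a covering argument gives:

> **(∗)** If $g_-<\lambda^\circ\le g_+$ on a compact set, with $g_-$ continuous, then the same bounds hold for these first bands once $M$ is large.

**Lemma 12.** *Every $\lambda_\Gamma$ is a uniform limit of first bands of two-phase media.*

*Proof.* Take $\delta=\alpha$ small and $\rho=\alpha^2+\sum_im_i\varphi_i$, where $\varphi_i$ is a smooth probability density in $B_i$, extended periodically. Constants below may depend on $\Gamma$ and the balls, but not on $\alpha$ or $\theta$.

Extend a minimizing vector $z$ by fixed cutoffs around the balls, and apply Lemma 11(ii). This gives $\lambda^\circ\le\lambda_\Gamma+C\alpha$.

Conversely, let $u$ minimize (11), with $\int\rho|u|^2=1$. Then $|z|\le C$ and $\|\nabla u\|^2\le C/\alpha$. Poincaré's inequality gives
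$$\alpha^2\|u\|^2\le C\alpha^2(\|\nabla u\|^2+|z|^2)\le C\alpha.$$
Hence $\sum m_i|z_i|^2\ge1-C\alpha$, and Lemma 11(i) gives $\lambda^\circ\ge\lambda_\Gamma-C\alpha$.

Now apply (∗), divide both coefficients by $\int_Y\rho$, and apply Lemma 10. ∎

## 6. Proof of Theorem 4

**Necessity.** By Theorem 3, the functions $\psi_j(\eta)=\varepsilon_j^{-2}\Psi_j(\varepsilon_j\eta)$ also converge to $\Lambda$ almost everywhere. For $t>0$, each $e^{-t\psi_j}$ is the characteristic function of a compound Poisson law. Take a vague limit of these laws and test against Schwartz functions. We find that $e^{-t\Lambda}$ agrees almost everywhere with a continuous positive definite function $\phi_t$.

By continuity, $0\le\phi_1\le1$ and $\phi_t=\phi_1^t$ everywhere. Also $\phi_1(0)>0$, since $\phi_1\not\equiv0$. Letting $t\to0$ shows that $\mathbf 1_{\{\phi_1>0\}}$ is positive definite. It is continuous at $0$, hence continuous everywhere, hence identically $1$.

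The Lévy–Khintchine theorem, applied to the real characteristic functions $(\phi_1/\phi_1(0))^t$, now shows that $-\log\phi_1$ has the form (1) with $\gamma\ge0$ and $\Sigma\ge0$. Coercivity gives $-\log\phi_1(\eta)\ge|\eta|^2$. Therefore
$$\Sigma\eta\cdot\eta=\lim_{r\to\infty}r^{-2}\big(-\log\phi_1(r\eta)\big)\ge|\eta|^2.$$

**Sufficiency.** First let $\Lambda=|\eta|^2+\psi$, where $\psi(\eta)=\sum_la_l(1-\cos y_l\cdot\eta)$ is a finite sum with $a_l>0$. Let $\eta$ range over a fixed compact set, and put $\theta=\varepsilon\eta$.

Use a network with one vertex, whose ball is centred at $0$ and has radius $r<1/4$. Give it loops of conductance $\varepsilon^2a_l/2$, with shifts $k_l$ satisfying $|\varepsilon k_l-y_l|\le\sqrt d\,\varepsilon$. Then, uniformly in $\eta$ as $\varepsilon\to0$,
$$\mathcal E_\theta(z)=\varepsilon^2(\psi(\eta)+o(1))|z|^2.$$
In (11) take $\alpha=1$, $\rho=1$ and $\delta=\varepsilon^2$.

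Choose a smooth map $\Phi$ such that $\Phi(x)-x$ is periodic, $\Phi=0$ on the ball, and $\Phi(x)=x$ at distance more than $2r$ from $\mathbb Z^d$. We can arrange $|\nabla\Phi|\le C$ independently of $r$. Lemma 11(ii), applied to $e^{i\theta\cdot\Phi}$, gives
$$\varepsilon^{-2}\lambda^\circ(\varepsilon\eta)\le(1+Cr^d)|\eta|^2+\psi(\eta)+o(1).$$

A normalized minimizer $u$ therefore has $\|\nabla u\|=O(\varepsilon)$. Poincaré's inequality for $|u|-|z|$, which vanishes on the ball, gives $|z|=1+O_r(\varepsilon)$. Since $\|\nabla u\|^2\ge|\theta|^2$, Lemma 11(i) gives
$$\varepsilon^{-2}\lambda^\circ(\varepsilon\eta)\ge|\eta|^2+\psi(\eta)-o(1).$$

Choose $r$ small, and apply (∗) and Lemma 10. Given any compact set and any tolerance, we obtain, for every sufficiently small $\varepsilon$, a coercive two-phase medium whose rescaled band is within that tolerance of $\Lambda$ on that set.

Finite cosine sums approximate the integral in (1) locally uniformly, by truncating and discretizing $\nu$. They also approximate $(\Sigma-I)\eta\cdot\eta$, because
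$$(\xi\cdot\eta)^2=\lim_{s\to0}2s^{-2}\big(1-\cos(s\,\xi\cdot\eta)\big).$$
Finally, $\gamma(1-e^{-n|\eta|^2})$ is an integral of the type in (1), and it tends to $\gamma$ locally uniformly away from $0$. A diagonal argument completes the proof. ∎

## 7. Proof of Theorem 5

Clearly 2 implies 1.

**1 implies 3.** For $n\ne0$, the map $re^{i\varphi}\mapsto re^{in\varphi}$ is $|n|$-Lipschitz on $\mathbb C$. Composition with it sends $H_\theta$ to $H_{n\theta}$, preserves $|u|$, and multiplies the energy by at most $n^2$. Hence $\lambda_1(n\theta)\le n^2\lambda_1(\theta)$. This also holds for $n=0$, and it passes to uniform limits.

**3 implies 2.** Fix $\delta>0$. We claim that for each $\theta_0$ there is a network with
$$\lambda_\Gamma>f-\delta\ \text{ everywhere},\qquad\lambda_\Gamma(\theta_0)<f(\theta_0)+\delta.\tag{12}$$
Assume this. Finitely many of the open sets $\{\lambda_\Gamma<f+\delta\}$ cover the torus. The first band of the disjoint union of the corresponding networks is the minimum of their first bands, so it is within $\delta$ of $f$. Lemma 12 then finishes the proof.

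To prove (12), put $\sigma=f(\theta_0)+\delta/2$. By hypothesis, $f(n\theta_0)\le\sigma n^2$ for every integer $n$.

*Case 1: $\theta_0$ has finite order $N$ in $\mathbb R^d/2\pi\mathbb Z^d$.* Choose $k_0\in\mathbb Z^d$ with $k_0\cdot\theta_0\equiv2\pi/N\pmod{2\pi}$. Choose a basis $k_1,\dots,k_d$ of the lattice $\{k\in\mathbb Z^d:k\cdot\theta_0\in2\pi\mathbb Z\}$. Define
$$g_0(\theta)=\sigma\Big(\frac N{2\pi}\operatorname{dist}(k_0\cdot\theta,2\pi\mathbb Z)\Big)^2,\qquad g_1(\theta)=\sum_{j=1}^d(1-\cos k_j\cdot\theta).$$
The zeros of $g_1$ are exactly the points $n\theta_0$ with $|n|\le N/2$. At these points $g_0=\sigma n^2\ge f$. By compactness, $g_0+Mg_1>f-\delta$ everywhere for large $M$. At $\theta_0$ this function is at most $\sigma$.

Take a cycle of $J$ unit masses with conductances $c=\sigma(NJ/2\pi)^2$. Give one edge the shift $k_0$ and the others the shift $0$. Its first band is
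$$4c\,\sin^2\frac{\operatorname{dist}(k_0\cdot\theta,2\pi\mathbb Z)}{2J},$$
which tends uniformly to $g_0$ as $J\to\infty$. At every vertex, attach loops with shifts $k_1,\dots,k_d$ and conductance $M/2$. This adds exactly $Mg_1$ to the band. So (12) holds for large $J$.

*Case 2: $\theta_0$ has infinite order.* Choose $\kappa>\max f$ so large that
$$\kappa(1-e^{-x/\kappa})\ge\min(x,\max f)-\delta/2\qquad(x\ge0).$$
Put $b_n=e^{-\sigma n^2/\kappa}$. Then $\kappa(1-b_n)\ge f(n\theta_0)-\delta/2$.

Let $\mathcal F_M(\theta)=\prod_{j=1}^d\big|M^{-1}\sum_{l=0}^{M-1}e^{il\theta_j}\big|^2$ be the normalized Fejér kernel. It has nonnegative Fourier coefficients, satisfies $0\le \mathcal F_M\le \mathcal F_M(0)=1$, and tends to $0$ locally uniformly away from $0$. Define
$$\phi_M(\theta)=\sum_{n\in\mathbb Z}b_n\mathcal F_M(\theta-n\theta_0).$$
This is an even trigonometric polynomial. Its coefficients are $\widehat{\mathcal F}_M(k)\sum_nb_ne^{-ink\cdot\theta_0}$, and they are nonnegative by Poisson summation for the Gaussian. Hence
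$$f_M=\kappa\big(\phi_M(0)-\phi_M\big)$$
is the first band of a network with one vertex.

The points $n\theta_0$ are distinct. By dominated convergence, $\phi_M(0)\to1$ and $\phi_M(\theta_0)\to b_1$. So $f_M(\theta_0)\to\kappa(1-b_1)\le\sigma$.

Now suppose that $\theta_M\to\theta$ along a subsequence. Then $\limsup\phi_M(\theta_M)$ is at most $b_n$ if $\theta=n\theta_0$, and equals $0$ if $\theta$ is not a multiple of $\theta_0$. In either case,
$$\liminf f_M(\theta_M)\ge f(\theta)-\delta/2.$$
By compactness, $f_M>f-\delta$ everywhere for large $M$. This proves (12), and with it the theorem. ∎

## References

[A] G. Allaire, *Shape Optimization by the Homogenization Method*, Springer, 2002.

[AN] G. Alessandrini, V. Nesi, Univalent σ-harmonic mappings, *Arch. Ration. Mech. Anal.* 158 (2001), 155–171.

[BC] M. Briane, J. Casado-Díaz, Asymptotic behaviour of equicoercive diffusion energies in dimension two, *Calc. Var. PDE* 29 (2007).

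[BS] M. Sh. Birman, T. A. Suslina, Second order periodic differential operators. Threshold properties and homogenization, *St. Petersburg Math. J.* 15 (2004).

[BV] M. Briane, M. Vanninathan, First Bloch eigenvalue in high contrast media, arXiv:1305.7209.

[CC] K. Cherednichenko, S. Cooper, Resolvent estimates for high-contrast elliptic problems with periodic coefficients, *Arch. Ration. Mech. Anal.* 219 (2016); arXiv:1404.5342.

[CK] S. Cooper, I. Kamotski, Quantitative high-contrast homogenisation of composite media with highly anisotropic fibres, arXiv:2611.18354.

[CKS] S. Cooper, I. Kamotski, V. P. Smyshlyaev, Quantitative multiscale operator-type approximations for asymptotically degenerating spectral problems, arXiv:2307.13151.

[COV] C. Conca, R. Orive, M. Vanninathan, On Burnett coefficients in periodic media, *J. Math. Phys.* 47 (2006).

[CS] M. Camar-Eddine, P. Seppecher, Closure of the set of diffusion functionals with respect to the Mosco-convergence, *Math. Models Methods Appl. Sci.* 12 (2002).

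[CV] C. Conca, M. Vanninathan, Homogenization of periodic structures via Bloch decomposition, *SIAM J. Appl. Math.* 57 (1997).

[D] E. B. Davies, *Heat Kernels and Spectral Theory*, Cambridge University Press, 1989.

[HL] R. Hempel, K. Lienau, Spectral properties of periodic media in the large coupling limit, *Comm. PDE* 25 (2000).

[K] A. Kazemi et al., Drawing dispersion curves: band structure customization via nonlocal phononic crystals, *Phys. Rev. Lett.* 131 (2023).

[LSW] W. Littman, G. Stampacchia, H. F. Weinberger, Regular points for elliptic equations with discontinuous coefficients, *Ann. Scuola Norm. Sup. Pisa* 17 (1963).

[Mo] U. Mosco, Composite media and asymptotic Dirichlet forms, *J. Funct. Anal.* 123 (1994).

[MS] A. Marino, S. Spagnolo, Un tipo di approssimazione dell'operatore $\sum D_i(a_{ij}D_j)$ con operatori $\sum D_j(\beta D_j)$, *Ann. Scuola Norm. Sup. Pisa* 23 (1969).

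[Ms] J. Moser, On the volume elements on a manifold, *Trans. Amer. Math. Soc.* 120 (1965).

[N] E. Nummelin, A splitting technique for Harris recurrent Markov chains, *Z. Wahrsch. Verw. Gebiete* 43 (1978).

[Z] V. V. Zhikov, On spectrum gaps of some divergent elliptic operators with periodic coefficients, *St. Petersburg Math. J.* 16 (2005).
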